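\documentclass[reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{assumG}{Assumption G}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\NL}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\langle#1\rangle}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\begin{document}

\title[Unique continuation for NLS without the GCC]{Unique continuation and its failure for nonlinear Schr\"odinger equations without the Geometric Control Condition}
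\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that analyticity and Gevrey regularity in time propagate, for semilinear Schr\"odinger equations, from any region whose complement carries no bounded quasimodes, and from any open subset of a flat two-dimensional torus. Loyola obtained this for analytic nonlinearities under the Geometric Control Condition. As a consequence, unique continuation and semiglobal stabilization hold from every nonempty open set on flat two-dimensional tori and on negatively curved surfaces. We then show that the geometric hypothesis cannot be removed. In every dimension $d\geq2$ we construct a smooth metric and a nonzero smooth solution of a defocusing equation, cubic if $d\geq3$ and quintic if $d=2$, which stays supported in a prescribed open set during a whole time interval.
\end{abstract}

\maketitle

\section{Introduction}

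Let $(\M,g)$ be a smooth compact connected Riemannian manifold of dimension $d$ without boundary, and let $\omega\subset\M$ be open and nonempty. This article concerns two questions about the equation
\begin{equation}\label{NLS}
i\partial_tu+\Delta_gu=f(u)\qquad\text{in }(0,T)\times\M.
\end{equation}
\begin{enumerate}
\item \textbf{Propagation of analyticity.} Does analyticity in time spread from $\omega$ to $\M$?
\item \textbf{Unique continuation.} Must a solution that vanishes on $(0,T)\times\omega$ be zero?
\end{enumerate}
Loyola \cite{Loy25} answered both positively when $f$ is real analytic and $\omega$ satisfies the Geometric Control Condition (GCC), which says that every geodesic meets $\omega$. For linear equations with time-analytic potentials, unique continuation needs no condition on $\omega$. One might therefore hope that the GCC can simply be deleted. We show that it can be weakened considerably, and that it cannot be deleted in any dimension $d\geq2$. When $d=1$, every $\omega$ satisfies it.

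\subsection{Main results}
We consider two classes of solutions.
\begin{enumerate}
\item[(A)] $u\in C^0([0,T],H^s(\M))$ with $s>d/2$.
\item[(B)] $d=2$, $f(u)=P'(|u|^2)u$ with $P$ a real polynomial, and $u\in C^0([0,T],H^1)\cap L^p([0,T],C^0(\M))$ for all $p<\infty$. Here we set $s=1$. The finite energy solutions of \cite[Theorem 2]{BGT04} are in this class.
\end{enumerate}

\begin{assumG}
One of the following holds.
\begin{enumerate}
\item[(G1)] For some open set $\omega_0\Subset\omega$,
\[
\inf\big\{\norm{(\Delta_g+\lambda)v}_{L^2}:\ v\in H^2(\M),\ \norm v_{L^2}=1,\ v=0\text{ on }\omega_0\big\}\xrightarrow[\lambda\to+\infty]{}+\infty.
\]
\item[(G2)] $(\M,g)$ is a flat two-dimensional torus. We then fix any nonempty open $\omega_0\Subset\omega$.
\end{enumerate}
\end{assumG}

The GCC implies (G1). Indeed, by compactness some $\omega_0\Subset\omega$ also satisfies the GCC. If (G1) failed, we would have normalized $v_h$ vanishing on $\omega_0$ with $(h^2\Delta_g+1)v_h=O(h^2)$. Their semiclassical measure would be an invariant probability on $S^*\M$ giving no mass to $S^*\omega_0$, which is impossible.

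Condition (G1) also holds for \emph{every} $\omega$ on a surface with Anosov geodesic flow, in particular on a negatively curved surface. There, by \cite[Theorem 2]{DJN22},
\[
\norm v_{L^2}\leq C\norm v_{L^2(\omega_0)}+C\lambda^{-1/2}\log\lambda\,\norm{(\Delta_g+\lambda)v}_{L^2}\qquad\text{for large }\lambda.
\]

We write $G^\sigma$ for the Gevrey class of order $\sigma\geq1$, defined by bounds $CR^kk!^\sigma$ on derivatives of order $k$ on compact sets. Thus $G^1$ is the real analytic class.

\begin{theorem}\label{thm:prop}
Let Assumption G hold and let $f\in G^\sigma(\R^2,\mathbb C)$ with $\sigma\geq1$. Let $u$ solve \eqref{NLS} in class (A) or (B). Suppose that $\chi u\in G^\sigma((0,T),H^s)$ for every $\chi\in C_c^\infty(\omega)$. Then $u\in G^\sigma((0,T),H^k(\M))$ for every $k$.
\end{theorem}

The case $\sigma=1$ under the GCC contains \cite[Theorem 1.1]{Loy25}.

\begin{theorem}\label{thm:ucp}
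Let Assumption G hold, let $f\in G^2$, and let $u$ solve \eqref{NLS} in class (A) or (B). If $\partial_tu=0$ in $(0,T)\times\omega$, then $\partial_tu=0$ in $(0,T)\times\M$. If in addition $f(0)=0$ and $u=0$ on $\omega$, or if $\operatorname{Re}(f(z)\bar z)>0$ for all $z\neq0$, then $u=0$.
\end{theorem}

The next result shows that both theorems are false without a geometric hypothesis, even for smooth solutions of the standard defocusing equations.

\begin{theorem}\label{thm:counter}
Let $f(u)=|u|^2u$ and $d\geq3$, or $f(u)=|u|^4u$ and $d\geq2$. Let $T>0$ and let $B$ be a nonempty open subset of a compact $d$-dimensional manifold $\M$. There exist a smooth metric $g$ on $\M$ and a solution $u\in C^\infty([0,T]\times\M)$ of \eqref{NLS} such that
\[
u\not\equiv0,\qquad\operatorname{supp}u\subset[0,T]\times B.
\]
If $\M=\T^d$ and $B$ is a slab $\{|x_1|<a\}$, then $g$ can be taken arbitrarily close in $C^\infty$ to a flat metric.
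\end{theorem}

This solution vanishes on $\omega=\M\setminus\overline B$. By the theorem of \cite{FLL24} recalled in Section \ref{s:ucp}, it is not analytic in time, nor even $G^2$. On $\T^2$, unique continuation for the quintic equation thus holds from every open set for a flat metric, and fails from the complement of a thin strip for arbitrarily close smooth metrics.

\begin{remark}
We do not decide unique continuation from an arbitrary open set for the cubic equation on a general surface, on flat tori of dimension at least $3$, or for general analytic metrics.
\end{remark}

\subsubsection{Application to stabilization}
Loyola deduced semiglobal stabilization under the GCC from his theorem and \cite{DGL06}. On the following surfaces any nonzero damping suffices.

\begin{corollary}\label{cor:stab}
Let $\M$ be a flat two-dimensional torus or an Anosov surface, and let $a\in C^\infty(\M,\R)$ with $a\not\equiv0$. Let $P$ be a real polynomial with $P(0)=0$ and $P'\geq c>0$ on $[0,\infty)$. For every $R_0$ there are $C,\gamma>0$ such that the solutions in the Strichartz class of
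\begin{equation}\label{damped}
i\partial_tu+\Delta_gu-a(1-\Delta_g)^{-1}a\,\partial_tu=P'(|u|^2)u,\qquad\norm{u(0)}_{H^1}\leq R_0,
\end{equation}
satisfy $\norm{u(t)}_{H^1}\leq Ce^{-\gamma t}\norm{u(0)}_{H^1}$ for $t\geq0$.
\end{corollary}

\subsubsection{Earlier work on unique continuation}
The plan of first proving analyticity in time and then applying a linear theorem is due to Joly and Laurent for waves, who also treated weak trapping in infinite time \cite{JL20}. Laurent and Loyola carried it out in finite time under the GCC \cite{LL24,Loy25}; see the survey \cite{LL26}. As in \cite{Loy25}, our starting point is a high-frequency estimate for the linearized equation. We replace the Galerkin reconstruction used there by a majorant argument, which also covers Gevrey classes. The passage from resolvent bounds to time-dependent estimates follows \cite{BZ04}, and averaging along directions on the torus follows \cite{BZ12,AM14}. The linear theorem we apply is that of Filippas, Laurent and L\'eautaud \cite{FLL24}.

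On the negative side, linear counterexamples with smooth potentials go back to Lascar and Zuily \cite{LZ82} for Schr\"odinger operators and to Alinhac and Baouendi \cite{AB95} for waves. Liao, L\"u and Zhang \cite{LLZ26} recently built global ones for waves under the GCC. In all these examples the potential is chosen to fit the solution, which is not possible for \eqref{NLS}. M\'etivier \cite{Met93} disproved the nonlinear Holmgren theorem for other equations. We know of no earlier counterexample for \eqref{NLS} with an analytic nonlinearity.

\subsection{Idea of the counterexample}
Suppose that a solution is already very small outside a slab. We cut it off in a thin layer and cancel the resulting error one Fourier mode at a time. For each mode we dig tiny wells in the metric, each trapping three high-frequency waves. The well is tuned so that their resonant interaction emits exactly that mode. After the correction, the solution is far smaller outside a slightly larger slab, and we iterate.

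Layers with increasing frequencies are familiar from \cite{LZ82,AB95}. Producing a low-frequency force by high-frequency interactions is the principle of convex integration (see \cite{Pen26} for singular solutions of the cubic equation) and of the Agrachev--Sarychev method \cite{Sar12}. Our expansions are those of weakly nonlinear geometric optics \cite{CDS10}, and we smooth at each stage as in the Nash--Moser scheme.

\subsection{Outline of the article}
Section \ref{s:lin} contains the linear estimates. Section \ref{s:nl} proves Theorems \ref{thm:prop} and \ref{thm:ucp} and Corollary \ref{cor:stab}. Section \ref{s:counter}, which is independent of the other two, proves Theorem \ref{thm:counter}.

\subsubsection*{Notation}
We write $L=i\partial_t+\Delta_g$. In Sections \ref{s:lin} and \ref{s:nl}, $I$ is a compact interval and $L^pX$ means $L^p(I,X)$.

\section{High-frequency estimates with time-dependent potentials}\label{s:lin}

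We consider solutions $z\in C^0(I,L^2)$ of
\begin{equation}\label{lin}
Lz=V_1z+V_2\bar z+F,\qquad z=0\text{ on }I\times\omega_0.
\end{equation}

\begin{proposition}\label{prop:lin}
Let Assumption G hold and let $V_1,V_2\in L^2(I,C^0(\M))$. In case (G2), assume also that $V_1$ belongs to $L^\infty L^\infty$ or to $L^\infty W^{1,1}$. Then the solutions of \eqref{lin} satisfy, for $m=0$,
\begin{equation}\label{key}
\norm z_{L^\infty H^{2m}}\leq C\norm F_{L^2H^{2m}}+C\norm z_{L^\infty H^{2m-2}}.
\end{equation}
If $V_1,V_2\in C^0(I,H^r)$ with $r>d/2$, then \eqref{key} holds for all integers $0\leq m\leq r/2$ and all solutions $z\in C^0(I,H^{2m})$.
\end{proposition}

The second assertion follows from the first applied to $\Delta_g^mz$, which also vanishes on $\omega_0$. Indeed, $H^r$ acts by multiplication on $L^2$ and $H^{2m}$. Approximating $V_j$ in $C^0(I,H^r)$ by smooth functions therefore gives
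\[
\norm{[\Delta_g^m,V_j]z}_{L^2}\leq\epsilon\norm z_{H^{2m}}+C_\epsilon\norm z_{H^{2m-2}}.
\]
It remains to treat $m=0$. We use repeatedly that, by Gronwall's lemma,
\begin{equation}\label{gron}
\norm z_{L^\infty L^2}\leq C\big(\norm{z(t)}_{L^2}+\norm F_{L^2L^2}\big)\qquad\text{for every }t\in I.
\end{equation}

\subsection{Absence of quasimodes}
Assume (G1) and let $\epsilon>0$. For all $\lambda\in\R$ and all $v\in H^2$ vanishing on $\omega_0$,
\[
\norm v_{L^2}\leq\epsilon\norm{(\Delta_g+\lambda)v}_{L^2}+C_\epsilon\norm v_{H^{-2}}.
\]
For large positive $\lambda$ this is (G1), and for the other $\lambda$ it follows from the spectral theorem. Apply it to the Fourier transform in time of $\theta z$, where $\theta\neq0$ is a fixed cutoff supported inside $I$. Plancherel's theorem gives
\[
\norm{\theta z}_{L^2L^2}\leq C\epsilon\big(\norm z_{L^\infty L^2}+\norm F_{L^2L^2}\big)+C_\epsilon\norm z_{L^\infty H^{-2}}.
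\]
By \eqref{gron}, this yields \eqref{key} for small $\epsilon$.

\subsection{Flat tori}
We need two lemmas. Frequencies $\xi,k$ range over the dual lattice.

\begin{lemma}\label{lem:nr}
On a flat torus, let $w_n$ be bounded in $C^0(I,L^2)$, with $Lw_n$ bounded in $L^2L^2$ and $w_n\to0$ in $L^\infty H^{-2}$. Let $a=a_0(t)e^{ik\cdot x}$ with $a_0\in C^1(I)$. Then $\int_{t_0}^te^{-is\Delta}(a\bar w_n)\,ds\to0$ in $L^\infty L^2$. If moreover $|\xi\cdot k|\geq c|\xi|$ on the Fourier supports of the $w_n$, with $c>0$, then the same holds with $aw_n$ in place of $a\bar w_n$, and $\iint a|w_n|^2\to0$.
\end{lemma}

\begin{proof}
Write $\hat w_n(t,\xi)=e^{-it|\xi|^2}c_n(t,\xi)$, so that $c_n$ is bounded in $H^1(I,\ell^2)$. The frequencies $|\xi|\leq R$ contribute $o(1)$. For the others, the time integrals oscillate with frequency $|k-\xi|^2+|\xi|^2$ in the first case and $|\xi+k|^2-|\xi|^2$ in the other two. One integration by parts bounds their contribution by $C/R$.
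\end{proof}

\begin{lemma}\label{lem:1d}
On a circle, let $V\in L^\infty L^\infty$ and let $\varphi\geq0$ be smooth and nonzero. Uniformly for $\kappa$ in a compact set, the solutions of $i\partial_tw+(\partial_x+i\kappa)^2w=Vw$ satisfy $\norm w^2_{L^\infty L^2}\leq C\iint\varphi|w|^2$.
\end{lemma}

\begin{proof}
Otherwise there are normalized solutions $w_n$ with $\kappa_n\to\kappa$ and $\iint\varphi|w_n|^2\to0$. A subsequence converges in $C^0(I,H^{-2})$ to a solution $w$ that vanishes on an interval in $x$. Cutting the circle there, $e^{i\kappa x}w$ becomes an $L^2$ solution $\tilde w$ of $L\tilde w=V\tilde w$ on $I\times\R$, supported in some set $\{1\leq x\leq X\}$.

Let $\phi=\tau(x^2-\gamma(t))$. The symmetric and antisymmetric parts of $e^\phi Le^{-\phi}$ have commutator $-\tau\gamma''-8\tau\partial_x^2+32\tau^3x^2$. Hence, for large $\tau$,
\[
\tau^{3/2}\norm{e^\phi v}_{L^2}\leq C\norm{e^\phi Lv}_{L^2}
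\]
whenever $v,Lv\in L^2$ and $v$ has compact support in $\{x\geq1\}$; nonsmooth $v$ are handled by mollification. Take $v=\theta(t)\tilde w$, where $\theta=1$ near a subinterval $I'$. Choose $\gamma=0$ on $I'$ and $\gamma\geq X^2$ on $\operatorname{supp}\theta'$. Letting $\tau\to\infty$ gives $w=0$ on $I'$, hence on $I$.

Lemma \ref{lem:nr} now applies to every $k\neq0$, since a bounded shift $\kappa_n$ does not affect its proof. So $\iint(\varphi-\varphi_0)|w_n|^2\to0$, where $\varphi_0>0$ is the mean of $\varphi$. Thus $w_n\to0$ in $L^2L^2$, which contradicts \eqref{gron}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lin} under (G2)]
Suppose that $\norm{z_n}_{L^\infty L^2}=1$, $F_n\to0$ in $L^2L^2$ and $z_n\to0$ in $L^\infty H^{-2}$. Fix a nonzero $\varphi\geq0$ in $C_c^\infty(\omega_0)$ and a direction $e\in S^1$. Let $\av a$ be the average of $a$ along the lines of direction $e$. It retains the Fourier modes $k\perp e$, and it is a contraction on $C^0(\M)$.

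\step{Step 1. The averaged equation.}
We claim that the solutions of $Lw=\av{V_1}w$ satisfy
\begin{equation}\label{avobs}
\norm w^2_{L^\infty L^2}\leq C_e\iint\av\varphi|w|^2.
\end{equation}
If no nonzero $k$ is orthogonal to $e$, then $\av{V_1}$ depends only on $t$ and $\av\varphi$ is a positive constant, so the claim is clear. Otherwise these $k$ form a group $\Z k_0$. Then $\av{V_1}$ and $\av\varphi$ depend only on $t$ and $k_0\cdot x$, and $\av{V_1}$ is bounded by hypothesis. The cosets of $\Z k_0$ decouple, and on each of them \eqref{avobs} is Lemma \ref{lem:1d}.

\step{Step 2. Localization near $e$.}
Let $\psi\in C^\infty(S^1,\R)$ be even and set $w_n=\psi(D/|D|)z_n$. This multiplier commutes with conjugation, and its commutator with a continuous function is compact on $L^2$. Hence
\[
Lw_n=V_1w_n+V_2\bar w_n+o(1)\ \text{ in }L^2L^2,\qquad\iint\varphi|w_n|^2\to0.
\]
Given $\epsilon>0$, approximate $V_1,V_2,\varphi$ within $\epsilon$ in $L^2C^0$ by finite sums of terms $a_0(t)e^{ik\cdot x}$. If $\psi$ is supported close enough to $\pm e$, the cone condition of Lemma \ref{lem:nr} holds for each of these $k$ with $k\cdot e\neq0$. Let $\tilde w_n$ solve the averaged equation with the same initial value as $w_n$. Duhamel's formula, Lemma \ref{lem:nr} and Gronwall's lemma give, with norms in $L^\infty L^2$,
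\[
\norm{w_n-\tilde w_n}\leq C\epsilon\norm{w_n}+o(1),\qquad\iint\av\varphi|w_n|^2\leq C\epsilon\norm{w_n}^2+o(1).
\]
If $\epsilon$ is small in terms of $C_e$, then \eqref{avobs} forces $w_n\to0$. A finite partition of unity on $S^1/\{\pm1\}$ now gives $z_n\to0$ in $L^\infty L^2$, a contradiction.
\end{proof}

\begin{remark}\label{rk:obs}
This proof used the vanishing on $\omega_0$ only through $\iint\varphi|z_n|^2\to0$. Under (G2), estimate \eqref{key} with $m=0$ therefore holds without the vanishing condition, after adding $C\norm z_{L^2(I\times\omega_0)}$ on the right.
\end{remark}

\section{Applications to the nonlinear equation}\label{s:nl}

\subsection{Propagation of Gevrey regularity}
Put $z_k=\partial_t^ku$ and $Df(u)z=V_1z+V_2\bar z$. Suppose that $u\in C^\infty(I,H^r)$ with $r>d/2$, and let $X=C^0(I,H^r)$ and $a_k=\norm{z_k}_X/k!^\sigma$. Fa\`a di Bruno's formula reads $\partial_t^kf(u)=Df(u)z_k+G_k$, where
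\[
G_k=\sum_{j=2}^k\frac1{j!}\sum_{\substack{k_1+\dots+k_j=k\\k_i\geq1}}\frac{k!}{k_1!\cdots k_j!}\,D^jf(u)[z_{k_1},\dots,z_{k_j}].
\]
The $H^r$ norm of $D^jf(u)$ involves only $j+O(1)$ derivatives of $f$, so it is at most $CR^jj!^\sigma$. Moreover $j!\,k_1!\cdots k_j!\leq k!$. Since $H^r$ is an algebra, we get, after enlarging $R$,
\begin{equation}\label{fdb}
\frac{\norm{G_k}_X}{k!^\sigma}\leq CQ_k,\qquad Q_k:=\sum_{j=2}^kR^j\sum_{k_1+\dots+k_j=k}a_{k_1}\cdots a_{k_j}.
\end{equation}
In particular, composition with a $G^\sigma$ function preserves $G^\sigma((0,T),H^r)$.

\begin{proof}[Proof of Theorem \ref{thm:prop}]
Fix a compact interval $I\subset(0,T)$ and $\chi\in C_c^\infty(\omega,\R)$ with $\chi=1$ on $\omega_0$.

\step{Step 1. Regularity in $\omega$.}
We have $\Delta_gu=f(u)-i\partial_tu$. By elliptic regularity and the composition property, $u\in G^\sigma((0,T),H^k_{\rm loc}(\omega))$ for every $k$. In class (B), the first iteration uses that $f$ is a polynomial and that $H^1\subset L^p$ for all $p<\infty$.

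\step{Step 2. Smoothness on $\M$.}
Suppose that $u\in C^0((0,T),H^r)$ with $r>d/2$, and let $2m\leq r<2m+2$. In class (B), start instead with $m=0$. The difference quotient $z^h=(u(\cdot+h)-u)/h$ solves
\[
Lz^h=V_1^hz^h+V_2^h\overline{z^h},
\]
where $V_j^h\to V_j$ in $C^0(I,H^r)$. In class (B) the convergence holds in $L^2C^0$, and $V_1\in L^\infty W^{1,1}$. By Step 1, $(1-\chi)z^h$ solves \eqref{lin} with
\[
\norm F_{L^2H^{2m}}\leq C+o(1)\norm{z^h}_{L^\infty H^{2m}}.
\]
By \eqref{NLS}, $z^h$ is bounded in $L^\infty H^{2m-2}$. So \eqref{key} shows that it is bounded in $L^\infty H^{2m}$. Hence $\partial_tu\in L^\infty H^{2m}$, and $u\in L^\infty H^{2m+2}$ by the equation. Duhamel's formula gives $u\in C^0(I,H^{2m+2})$. Iterating, $u$ is smooth on $(0,T)\times\M$.

\step{Step 3. Majorants.}
Take $r=2m>d/2$ and apply \eqref{key} to $(1-\chi)z_k$, whose source is $F=(1-\chi)G_k-[\Delta_g,\chi]z_k$. The equation gives, for $k\geq2$,
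\[
\norm{z_k}_{L^\infty H^{2m-2}}\leq C\norm{z_{k-1}}_X+\norm{G_{k-1}}_X.
\]
With Step 1 and \eqref{fdb} we obtain, setting $a_0=Q_0=Q_1=0$,
\[
a_k\leq C\big(R^k+a_{k-1}+Q_k+Q_{k-1}\big),\qquad k\geq1.
\]
The right side involves only $a_1,\dots,a_{k-1}$. By induction, $a_k$ is at most the $k$th Taylor coefficient of the solution $\mathsf A(\zeta)$ of
\[
\mathsf A=C\Big(\frac{R\zeta}{1-R\zeta}+\zeta\mathsf A+(1+\zeta)\frac{R^2\mathsf A^2}{1-R\mathsf A}\Big),\qquad\mathsf A(0)=0.
\]
This solution is holomorphic near $0$ by the implicit function theorem. Thus $a_k\leq C_1R_1^k$, and $m$ was arbitrarily large.
\end{proof}

\subsection{Unique continuation}\label{s:ucp}
We use the following result \cite[Theorems 1.2 and 1.5, and Section 1.3.3 for the antilinear term]{FLL24}. If $V_1,V_2\in G^2((0,T),L^\infty(\M))$, and $z\in L^2_{\rm loc}((0,T),H^1)$ solves $Lz=V_1z+V_2\bar z$ and vanishes on $(0,T)\times\omega$, then $z=0$.

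\begin{proof}[Proof of Theorem \ref{thm:ucp}]
By Theorem \ref{thm:prop}, $u$ and the coefficients of $Df(u)$ are $G^2$ in time with values in every $H^k$. The result just recalled gives $\partial_tu=0$. If $f(0)=0$, we write $f(u)=\int_0^1Df(\tau u)u\,d\tau$ and apply it to $u$ itself. The last case follows from $\int|\nabla u|^2+\operatorname{Re}(f(u)\bar u)=0$.
\end{proof}

\subsection{Stabilization}
We follow the compactness argument of \cite{DGL06}. From that article we use the well-posedness of \eqref{damped} and the Strichartz bounds on bounded sets of $H^1$, which require no geometric condition.

\begin{proof}[Proof of Corollary \ref{cor:stab}]
The energy $E(u)=\int|\nabla u|^2+P(|u|^2)$ is comparable to $\norm u_{H^1}^2$ on bounded sets, and $\frac d{dt}E(u)=-2\norm{a\partial_tu}^2_{H^{-1}}$. It thus suffices to prove $E(u(0))\leq C\norm{a\partial_tu}^2_{L^2H^{-1}}$ on $I=[0,1]$ for solutions of bounded energy.

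Suppose instead that $\alpha_n=\norm{u_n(0)}_{H^1}$ is bounded and $\norm{a\partial_tu_n}_{L^2H^{-1}}=o(\alpha_n)$. The damping term is then $o(\alpha_n)$ in $L^2H^1$. For each large $p$, the Strichartz estimates bound $u_n$ in $L^p$ with values in a H\"older space. A subsequence therefore converges in $C^0(I,L^2)$ and in every $L^pC^0$ to a class (B) solution $u$ of \eqref{NLS} with $a\partial_tu=0$. By Theorem \ref{thm:ucp}, $u=0$. It follows that $f(u_n)-P'(0)u_n=o(\alpha_n)$ in $L^2H^1$.

Let $v_n$ solve $Lv_n=P'(0)v_n$ with $v_n(0)=u_n(0)/\alpha_n$. By Duhamel's formula and the equations, $a\partial_tv_n\to0$ in $L^2H^{-1}$, while $\norm{\partial_tv_n(0)}_{H^{-1}}\geq c>0$. On the other hand,
\[
\norm\phi_{H^{-1}}\leq C\norm{ae^{it\Delta_g}\phi}_{L^2H^{-1}}+C\norm\phi_{H^{-2}}.
\]
This is the $L^2$ observability estimate (Remark \ref{rk:obs}, or \cite{DJN22} for Anosov surfaces) applied to $(1-\Delta_g)^{-1/2}\phi$. The last term is removed by compactness, because a free solution vanishing on $\{a\neq0\}$ is zero, as one sees by mollifying it in time. Taking $\phi=\partial_tv_n(0)$ gives a contradiction.
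\end{proof}

\section{Failure of unique continuation}\label{s:counter}

\subsection{Reduction to an iteration step}
Let $(d,r)=(3,2)$ or $(2,4)$, and put $\NL(u)=|u|^ru$. We work on $M=\T_x\times\T_y^{d-1}$, where $\T=\R/2\pi\Z$ and $|x|\leq\pi$. Given positive smooth functions $W=(W_i(x))_{1\leq i<d}$, set $A=\prod W_i^{-1}$. The metric $A^{-1}dx^2+\sum W_i^{-1}dy_i^2$ has volume form $dx\,dy$, and for it
\[
L=i\partial_t+\partial_xA\partial_x+\sum_iW_i\partial_{y_i}^2.
\]
We write $\E(u)=Lu-\NL(u)$. In this section $\partial^\alpha$ denotes derivatives in $(t,y)$ only; they commute with $L$. We put $\norm f=\sup_t\norm{f(t)}_{H^2(M)}$, which is an algebra norm up to a constant.

For large integers $q$ and $\Lambda$, define
\[
\ell=\Lambda^{-10},\quad\delta=\ell^{q+1},\quad N=\delta^{-2},\quad\nu=N\delta^{1/2},\quad b=N^{-q^2},\quad\tilde\Lambda=N^6.
\]
Here $\ell$ and $\delta$ will be the width and depth of the wells, and $N$ and $b$ the frequency and amplitude of the trapped waves. Note that $\ell^{-2}\leq N$, $\nu\ell\geq\Lambda$ and $N\Lambda^3\leq\nu^2$. Define $S_q$, $\varepsilon$ and $s_q$ by
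\[
\Lambda^{-S_q}=b^{20},\qquad\varepsilon=\tilde\Lambda^{-S_{q+1}-1},\qquad\Lambda^{6-s_q/4}=\varepsilon.
\]
The integers $S_q$ and $s_q$ depend only on $q$ and increase with $q$. We consider smooth solutions of $\E(u)=0$ on $J\times M$ such that
\begin{equation}\label{H0}
\begin{gathered}
{}[-1,1]\subset J\subset[-2,2],\qquad\norm u\leq1,\qquad\norm{W-1}_{C^4}\leq\tfrac12,\\
W=1\text{ for }|x|\geq a,\qquad0<a\leq1,
\end{gathered}
\end{equation}
and
\begin{equation}\tag{$H_{q,\Lambda}$}
\norm{\partial^\alpha u}\leq\Lambda^{|\alpha|/2}\ \text{ for }1\leq|\alpha|\leq s_q,\qquad\sup_t\norm{u(t)}_{H^2(|x|>a)}\leq\Lambda^{-S_q}.
\end{equation}

\begin{proposition}\label{prop:step}
There are $q_0$ and thresholds $\Lambda_*(q)$ with the following property. Assume \eqref{H0} and $(H_{q,\Lambda})$, with $q\geq q_0$ and $\Lambda\geq\Lambda_*(q)$. Let $\tilde a=a+3\Lambda^{-3}$, and let $\tilde J$ be $J$ shortened by $\Lambda^{-1/2}$ at each end. Then there are $\tilde W$, equal to $1$ for $|x|\geq\tilde a$, and a smooth solution $\tilde u$ on $\tilde J\times M$ for the metric given by $\tilde W$, such that $(H_{q+1,\tilde\Lambda})$ holds with $\tilde a$ and
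\[
\norm{\tilde W-W}_{C^q}\leq\Lambda^{-1},\qquad\max_{|\alpha|\leq q}\norm{\partial^\alpha(\tilde u-u)}\leq b^{1/2},\qquad\norm{(\tilde u-u)(0)}_{L^2}\geq b^2.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Start from $W=1$, $u=0$, $J=[-2,2]$ and a small $a=a_0$. Take any $q\geq q_0$ and a very large $\Lambda$, and apply the proposition repeatedly. After each step, replace $\Lambda$ by $\tilde\Lambda$, and increase $q$ by one if $\tilde\Lambda\geq\Lambda_*(q+1)$. This is allowed because $(H_{q+1,\tilde\Lambda})$ implies $(H_{q,\tilde\Lambda})$. The increments are summable, so \eqref{H0} persists with $a\leq2a_0$, and $q\to\infty$.

The functions $W$ converge in $C^\infty$, and every $\partial^\alpha u$ converges in $C^0([-1,1],H^2)$. The limit $u$ solves the equation for the limiting metric, so it is also smooth in $x$. It vanishes for $|x|>2a_0$. The successive values of $b$ satisfy $b_{n+1}\leq b_n^{100}$, hence
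\[
\norm{u(0)}_{L^2}\geq b_0^2-\sum_{n\geq1}b_n^{1/2}>0.
\]
The limiting metric is as close to the flat one as we wish, by the choice of the initial $q$ and $\Lambda$.

Higher dimensions follow by taking the product with a flat torus. With $\lambda^2=2/T$, the function $\lambda^{2/r}u(\lambda^2t-1)$ is a solution on $[0,T]$ for the metric $\lambda^{-2}g$. Finally, $(-\pi,\pi)\times\T^{d-1}$ embeds in any open set $B$ of any $d$-manifold. We keep the metric on the image of $\{|x|\leq3\}$, extend it smoothly, and extend $u$ by zero.
\end{proof}

The rest of the section proves Proposition \ref{prop:step}. Constants may depend on $q$, but not on $\Lambda$, $W$, $u$, $a$ or $J$. In expressions $N^C$, the exponent is \emph{absolute}.

\subsection{Resonant wells}
Let $Y=\{a+\Lambda^{-3}\leq|x|\leq a+3\Lambda^{-3}\}$. A \emph{label} is a pair $\zeta=(\tau,n)\in\Z\times\Z^{d-1}$ with $|\zeta|\leq\Lambda^2$. We write $e_\zeta=e^{i(n\cdot y-\tau t)}$. To each label we assign two closed intervals of length $8\ell$, called \emph{cells}, in each component of $\{a+2\Lambda^{-3}<|x|<a+3\Lambda^{-3}\}$. There are $O(\Lambda^6)$ cells, so they can be taken pairwise disjoint. We change $W$ only in the cells.

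Fix a cell with label $(\tau,n)$ and center $x_0$, and put $z=(x-x_0)/\ell$. Let $\beta\in C_c^\infty(-4,4)$ be even, zero on $[0,1]$, positive and nondecreasing on $(1,3]$, and equal to $1$ on $[2,3]$. With $\mu=\rho\ell^{-2}N^{-2}$, we set
\[
\begin{array}{lll}
d=3:&\tilde W_{1,2}=1+\delta\beta(z)\pm\mu\gamma(z),&(\eta_1,\eta_2,\eta_3)=\big((1,1),(1,-1),(2,0)\big),\\[2pt]
d=2:&\tilde W_1=1+\delta\beta(z)-\mu\gamma(z),&(\eta_1,\eta_2,\eta_3)=(3,1,4).
\end{array}
\]
If $d=3$, then $\gamma\in C_c^\infty(-4,4)$ equals $1$ on $[-3,3]$. If $d=2$, then $\rho\geq0$, and $\gamma\in C_c^\infty(-1,1)$ is a fixed even function, nonincreasing in $|z|$, chosen below. The parameter $\rho$ depends on the cell and is bounded, so $\norm{\tilde W-W}_{C^q}\leq C\ell$. From now on $A$, $L$ and $\E$ refer to $\tilde W$.

For $j=1,2,3$, let $\xi_j=N\eta_j+n$ and $Q_j=\sum_i\tilde W_i\,\xi_{j,i}^2$. Let $E_j$ be the lowest Dirichlet eigenvalue of $-\partial_xA\partial_x+Q_j$ on $\{|z|<3\}$. Let $\phi_j>0$ be its eigenfunction, with maximum $1$, and put $\theta_j=\xi_j\cdot y-E_jt$.

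\begin{lemma}\label{lem:well}
One can choose a bounded $\rho$ such that
\begin{equation}\label{res}
e^{i(\theta_1+\theta_2-\theta_3)}=e_\zeta\quad(d=3),\qquad e^{i(\theta_3+2\theta_2-2\theta_1)}=e_\zeta\quad(d=2).
\end{equation}
Moreover $E_j=N^2|\eta_j|^2+O(N\Lambda^2)$, $|\partial_x^k\phi_j|\leq C_k\nu^k$, and $\phi_j\geq\frac12$ for $|x-x_0|\leq c/\nu$. All derivatives of $\phi_j$ are $O(\Lambda^{-\infty})$ on $\frac94\leq|z|\leq3$.
\end{lemma}

\begin{proof}
The spatial frequencies in \eqref{res} match, so only the energies need tuning. They depend continuously on $\rho$.

Let $d=3$. On $|z|\leq1$, the function $Q_j$ is constant and equal to its minimum. Hence $E_j=Q_j(x_0)+O(\ell^{-2})$, uniformly for $|\mu|\leq\delta$. This gives
\[
E_1+E_2-E_3=-4\rho\ell^{-2}+O(\ell^{-2}),
\]
and the intermediate value theorem provides a bounded $\rho$ for which this equals $\tau$.

Let $d=2$ and write $E_j=\xi_j^2+\ell^{-2}\epsilon_j$. Since $\xi_3^2+2\xi_2^2-2\xi_1^2=n^2$, we need
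\[
\epsilon_3+2\epsilon_2-2\epsilon_1=\ell^2(\tau-n^2)=o(1).
\]
Now $\epsilon_j$ is the lowest Dirichlet eigenvalue on $(-3,3)$ of $-\partial_zA\partial_z+\ell^2\xi_j^2\delta\beta-\rho(\xi_j/N)^2\gamma$. As $\Lambda\to\infty$, we have $A\to1$ and $\ell^2\xi_j^2\delta\to\infty$. So, for fixed $\rho$, $\epsilon_j\to e(\rho\eta_j^2)$, where $e(s)$ is the lowest Dirichlet eigenvalue of $-\partial_z^2-s\gamma$ on $(-1,1)$. The upper bound follows from a test function. For the lower bound, normalized minimizers are bounded in $H^1$ and their limits vanish where $\beta>0$.

It thus suffices that $\Gamma(\rho)=e(16\rho)+2e(\rho)-2e(9\rho)$ change sign. We have $\Gamma(0)=\pi^2/4$. If $\gamma$ is replaced by the Dirac mass at $0$, then for large $s$ we have $e(s)=-k^2$ with $2k\coth k=s$. In that case $\Gamma(\rho)=-24\rho^2+o(1)$ as $\rho\to\infty$. Fix $\rho_1$ where this is negative, and then a smooth $\gamma$ close enough to the Dirac mass that $\Gamma(\rho_1)<0$. The intermediate value theorem gives $\rho\in[0,\rho_1]$.

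In both cases $E_j=|\xi_j|^2+O(\ell^{-2})$. We have $(A\phi_j')'=(Q_j-E_j)\phi_j$ with $|Q_j-E_j|\leq C\nu^2$, which gives the derivative bounds. The function $\phi_j$ is even and $Q_j$ is nondecreasing in $|z|$. So $A\phi_j'$ vanishes at $z=0$, first decreases and then increases, and is nonpositive at $z=3$. Hence the maximum of $\phi_j$ is at $x_0$, which gives the lower bound. On $2\leq|z|\leq3$ the coefficients are constant and $Q_j-E_j\geq c\nu^2$. There $\phi_j$ is a hyperbolic sine, and it is $O(e^{-c\nu\ell})$ for $|z|\geq\frac94$.
\end{proof}

Let $\psi_j$ be $\phi_j$ multiplied by a fixed cutoff in $z$, equal to $1$ for $|z|\leq\frac94$ and supported in $|z|\leq\frac52$. Define
\[
p=b\big(\psi_1e^{i\theta_1}+\psi_2e^{i\theta_2}\big)\quad\text{on each cell},\qquad p=0\quad\text{elsewhere}.
\]

\subsection{Two linear problems}
We write $f=\OO(\eta)$ if, for all $\alpha$ and $k$,
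\begin{equation}\label{class}
\sup_t\norm{\partial^\alpha f(t)}_{H^2(|x|>a)}+\nu^{-k}\sup_{\text{cells}}|\partial^\alpha\partial_x^kf|\leq C_{\alpha,k}\,\eta\,\Lambda^{|\alpha|}.
\end{equation}
A \emph{profile} is a finite sum
\[
w=w_0+\sum_{m\in\Z^2\setminus\{0\}}e^{i(m_1\theta_1+m_2\theta_2)}w_m,
\]
where on each cell $\theta_1,\theta_2$ are the phases of that cell. The \emph{mean part} $w_0$ is smooth and supported in $Y$. The other amplitudes are smooth and supported in the parts $\{|z|\leq\varrho\}$ of the cells, for some $\varrho\in[\frac52,3)$. The amplitudes are part of the data, and $w=\OO(\eta)$ means that each of them is $\OO(\eta)$. Profiles are closed under products and conjugation, and sizes multiply. Lemma \ref{lem:well} gives $p=\OO(N^Cb)$ and $Lp=\OO(\varepsilon)$.

Each of the next two lemmas shortens the time interval by $\Lambda^{-1}$ at each end, because we first multiply $F$ by a time cutoff at that scale. The first lemma also increases $\varrho$ by a small fixed amount. They will be applied a number of times that depends only on $q$.

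\begin{lemma}\label{lem:osc}
Let $F=\OO(\eta)$ be a profile with $F_0=0$ and $\eta\leq1$. There is a profile $Z=\OO(N^C\eta)$ with $LZ=F+\OO(\varepsilon)$.
\end{lemma}

\begin{proof}
We treat one cell and one $m\neq0$; summing over the cells costs a factor $\Lambda^6$. Put $k=m_1\xi_1+m_2\xi_2$ and $\varpi=m_1E_1+m_2E_2$. On the amplitude $Z_m$, the operator $L$ acts as
\[
L_m=i\partial_t+\varpi+\partial_xA\partial_x+\sum_i\tilde W_i(\partial_{y_i}+ik_i)^2=-c_mN^2+\mathcal R,
\]
where
\[
c_m=|m_1\eta_1+m_2\eta_2|^2-m_1|\eta_1|^2-m_2|\eta_2|^2\in\Z.
\]
By Lemma \ref{lem:well}, applying $\mathcal R$ multiplies the bounds on the cell in \eqref{class} by $C\nu^2=C\delta N^2$.

\step{Case $c_m\neq0$.}
Take $Z_m=-\sum_{j<K}(c_mN^2)^{-j-1}\mathcal R^jF_m$. The error is $\OO(N^C\delta^K)$, which is $\OO(\varepsilon)$ for $K$ large.

\step{Case $c_m=0$.}
Then $m_1\eta_1+m_2\eta_2\neq0$. This is clear for $d=3$. For $d=2$ it holds because $3m_1+m_2=9m_1+m_2=0$ forces $m=0$. Hence $|k|\geq N/2$.

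Solve $L_mZ_m=F_m$ on $\{|z|<3\}$ with Dirichlet conditions and zero initial data. The spatial operator is self-adjoint and $\partial^\alpha$ commutes with $L_m$, so
\[
\sup_t\norm{\partial^\alpha Z_m}_{L^2}\leq C_\alpha\eta\Lambda^{|\alpha|}.
\]
The equation $\mathcal RZ_m=F_m$ expresses $\partial_x(A\partial_xZ_m)$ in terms of these derivatives. By induction, each $x$-derivative costs a factor $\nu$ in $L^2$. Sobolev embedding then gives the bounds \eqref{class} on $\{|z|<3\}$, with $N^C\eta$ in place of $\eta$.

On $\varrho<|z|<3$ the source vanishes and the coefficients are constant. The equation there reads
\[
A\partial_x^2Z_m-\mathsf qZ_m=\mathcal R'Z_m,\qquad\mathsf q=\sum_i\tilde W_ik_i^2-\varpi=\delta|k|^2+O(N\Lambda^2)\geq c\nu^2.
\]
Here $\mathcal R'$ involves only $(t,y)$-derivatives and costs a factor $CN\Lambda$. Multiply by $\kappa^2\bar Z_m$, where $\kappa(z)$ is a cutoff supported in this region, and integrate at fixed $t$. We get
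\[
\norm{\kappa Z_m}_{L^2}\leq C(\nu\ell)^{-1}\norm{Z_m}_{L^2(\operatorname{supp}\kappa)}+C\nu^{-2}\norm{\mathcal R'Z_m}_{L^2(\operatorname{supp}\kappa)},
\]
and likewise for every $\partial^\alpha Z_m$. This gains a factor $\Lambda^{-1}$ on a smaller set. By iteration, all derivatives of $Z_m$ are $O(\Lambda^{-\infty})$ on compact subsets of $\varrho<|z|<3$. Cutting $Z_m$ off there produces an error $\OO(\varepsilon)$.
\end{proof}

The mean part is not confined by the wells. We cancel it by adding a third wave.

\begin{lemma}\label{lem:mean}
Let $F=F_0=\OO(\eta)$ be supported in $Y$, with $\eta\leq1$. There are profiles $v=v_0=\OO(N^C\eta)$ and $\mathsf s=\OO(N^C\eta b^{-r})$ such that
\[
L\mathsf s=\OO(\varepsilon),\qquad Lv-\big(D\NL(p)\mathsf s\big)_0=F+\OO(\varepsilon).
\]
\end{lemma}

\begin{proof}
On each cell take $\mathsf s=\varsigma\psi_3e^{i\theta_3}$, with a constant $\varsigma\in\mathbb C$ depending on the cell. By \eqref{res}, $\mathsf s$ is a profile. For $d=3$ it has $m=(1,1)$ and amplitude $\varsigma\psi_3\bar e_\zeta$. For $d=2$ it has $m=(2,-2)$ and amplitude $\varsigma\psi_3e_\zeta$. The differential $D\NL(p)\mathsf s$ equals $2|p|^2\mathsf s+p^2\bar{\mathsf s}$ or $3|p|^4\mathsf s+2|p|^2p^2\bar{\mathsf s}$, respectively. Its mean part is $c\,\Sigma(x)e_\zeta$, where
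\[
\begin{array}{lll}
d=3:&c=2b^2\bar\varsigma,&\Sigma=\psi_1\psi_2\psi_3,\\[2pt]
d=2:&c=3b^4\varsigma,&\Sigma=\psi_1^2\psi_2^2\psi_3.
\end{array}
\]
So $c$ can be prescribed freely in each cell. Moreover $\Sigma\geq0$ and $\int\Sigma\geq N^{-1}$.

After the time cutoff, expand $F=\sum_{\zeta\in\Z^d}F_\zeta(x)e_\zeta$ on $(-\pi,\pi)\times\T^{d-1}$. By \eqref{class}, the $H^2$ norm of $F_\zeta$ and the suprema of $\nu^{-k}|\partial_x^kF_\zeta|$ on the cells are at most $C\eta(1+|\zeta|/\Lambda)^{-K}$, for every $K$. The modes $|\zeta|>\Lambda^2$ therefore sum to $\OO(\varepsilon)$.

Fix a label $\zeta$ and a component of $Y$, and let $\Sigma,\Sigma'$ belong to the two corresponding cells. We must solve
\begin{equation}\label{ode}
(Av_\zeta')'+\Big(\tau-\sum_i\tilde W_in_i^2\Big)v_\zeta=F_\zeta+c\Sigma+c'\Sigma'
\end{equation}
with zero Cauchy data at both ends of the component. This is possible exactly when the right side is orthogonal to the solutions of the homogeneous equation. Let $h_1,h_2$ be the homogeneous solutions with $(h,Ah')$ equal to $(1,0)$ and $(0,1)$ at one end. The potential in \eqref{ode} is $O(\Lambda^4)$ and the interval has length $2\Lambda^{-3}$. Hence $h_1,h_2$ are bounded, and
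\[
G(x,x')=h_1(x)h_2(x')-h_2(x)h_1(x')
\]
is comparable to $x'-x$. The determinant of the linear system for $(c,c')$ is
\[
\iint\Sigma(x)\Sigma'(x')G(x,x')\,dx\,dx'.
\]
The supports of $\Sigma$ and $\Sigma'$ are at distance at least $\ell$, so its modulus is at least $N^{-3}$. Thus \eqref{ode} has a solution supported in $Y$, with
\[
|c|+|c'|+\norm{v_\zeta}_{H^2}\leq N^C\norm{F_\zeta}_{L^2}.
\]
On the cells, \eqref{ode} shows that each further derivative of $v_\zeta$ costs at most a factor $\nu$. Set $v=\sum v_\zeta e_\zeta$, summed over the labels. The decay of $F_\zeta$ in $|\zeta|/\Lambda$ absorbs the derivatives falling on $e_\zeta$, which gives the bounds on $v$ and $\mathsf s$. Finally, $L\mathsf s=\OO(\varepsilon)$ by Lemma \ref{lem:well}.
\end{proof}

\subsection{Proof of the iteration step}
Put $\vartheta=b^{-1/100}$. We choose $q_0$ so large that $\vartheta$ exceeds all the factors $N^C$ above.

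\step{Step 1. Smoothing and cutoff.}
Let $u^\sharp$ be the convolution of $u$ in $(t,y)$, at scale $\Lambda^{-1}$, with a smooth compactly supported kernel of integral $1$ whose moments of orders $1,\dots,s_q-1$ vanish. By $(H_{q,\Lambda})$, both $u-u^\sharp$ and $\NL(u)-\NL(u)^\sharp$ have norm $O(\Lambda^{-s_q/2})$. Also $\norm{\partial^\alpha(u-u^\sharp)}\leq C\varepsilon$ for $|\alpha|\leq q$.

For the old metric, the error of $u^\sharp$ is $R^\sharp=\NL(u)^\sharp-\NL(u^\sharp)$. It satisfies $\norm{R^\sharp}\leq C\Lambda^{-s_q/2}$ and $\norm{\partial^\alpha R^\sharp}\leq C_\alpha\Lambda^{|\alpha|}$. Interpolating between orders $0$ and $2|\alpha|$ gives
\[
\norm{\partial^\alpha R^\sharp}\leq C_\alpha\Lambda^{|\alpha|-s_q/4}\qquad\text{for all }\alpha.
\]

Let $\chi(x)$ be a cutoff at scale $\Lambda^{-3}$, equal to $1$ for $|x|\leq a+\Lambda^{-3}$ and to $0$ for $|x|\geq a+2\Lambda^{-3}$. Its support avoids the cells, so
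\[
\E(\chi u^\sharp)=\chi R^\sharp+F^\sharp,\qquad F^\sharp=[\partial_x^2,\chi]u^\sharp+(\chi-\chi^{r+1})\NL(u^\sharp),
\]
and $\norm{\partial^\alpha(\chi R^\sharp)}\leq C_\alpha\varepsilon\Lambda^{|\alpha|}$. On $\{|x|>a\}$, the $H^2$ norm of $\partial^\alpha u^\sharp$ is $O(b^{20}\Lambda^{|\alpha|})$. There we also have $\partial_x^2u^\sharp=-i\partial_tu^\sharp-\Delta_yu^\sharp+\NL(u)^\sharp$, which controls the extra $x$-derivative in the commutator. Hence $\chi u^\sharp$ and $F^\sharp$ are $\OO(b^{19})$, and $F^\sharp$ is supported in $Y$.

\step{Step 2. Approximate solution.}
We construct profiles $w$ and $F$ such that $U=\chi u^\sharp+p+w$ satisfies
\begin{equation}\label{ind}
\E(U)=\chi R^\sharp+F+\OO(\varepsilon),\qquad w=\OO(b^{r+1/2}),\qquad F=\OO(\eta),\qquad\eta\leq b^{2r+9/10}.
\end{equation}
Since $\NL$ is a homogeneous polynomial and $U=\OO(\vartheta b)$, adding a profile $\OO(\eta')$ with $\eta'\leq b$ changes $\NL(U)$ by a profile $\OO((\vartheta b)^r\eta')$.

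For $w=0$ the error is $F^\sharp-\NL(p)$. Every term of $\NL(p)$ has $m_1+m_2=1$, so its mean part is zero. Lemma \ref{lem:osc} removes it with $w=\OO(\vartheta(\vartheta b)^{r+1})$. The new error is $\OO(\vartheta(\vartheta b)^{2r+1})$, so \eqref{ind} holds with $\eta=b^{2r+9/10}$.

Given \eqref{ind}, apply Lemma \ref{lem:mean} to $-F_0$ and add $v+\mathsf s$ to $w$. Here $v=\OO(\vartheta\eta)$ and $\mathsf s=\OO(\vartheta\eta b^{-r})$, and both are $\OO(b^{r+1/2})$. Since $U-p=\OO(b^{r+1/2})$, the remainder $\NL(U+v+\mathsf s)-\NL(U)-D\NL(p)\mathsf s$ has size
\[
(\vartheta b)^r\vartheta\eta+(\vartheta b)^{r-1}b^{r+1/2}\,\vartheta\eta b^{-r}\leq2b\eta.
\]
The mean part of the new error is therefore $\OO(b\eta)$, and its oscillating part is $\OO(\vartheta^{r+1}\eta)$. We remove the oscillating part by Lemma \ref{lem:osc}, which leaves an error of size $(\vartheta b)^r\vartheta^{r+2}\eta\leq b\eta$. So \eqref{ind} holds with $b\eta$ in place of $\eta$.

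After a number of repetitions depending only on $q$, we have $\eta\leq\varepsilon$. A derivative in $t$ or $y$ of a phase costs at most $CN^2$ or $CN$, respectively. We conclude that, for all $\alpha$,
\[
\norm{\partial^\alpha U}\leq C_\alpha N^{2|\alpha|},\qquad\norm{\partial^\alpha\E(U)}\leq C_\alpha N^{2|\alpha|+2}\varepsilon,\qquad U=0\text{ for }|x|\geq\tilde a.
\]

\step{Step 3. Exact solution.}
The steps above shortened $J$ by $O(\Lambda^{-1})$. Let $\chi_0(t)$ be a last cutoff at scale $\Lambda^{-1}$, equal to $1$ on $\tilde J$. Solve
\[
Lh=\chi_0(t)\big(\NL(U+h)-\NL(U)-\E(U)\big),\qquad h=0\text{ before the support of }\chi_0.
\]
The linear group is bounded on $H^2$, uniformly, by \eqref{H0}. Each $\partial^\alpha h$ solves the differentiated equation with zero data. Hence
\[
\mathsf y(t)=\max_{|\alpha|\leq s_{q+1}}N^{-2|\alpha|}\norm{\partial^\alpha h(t)}_{H^2}
\]
satisfies
\[
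\mathsf y(t)\leq C\int^t\big(\mathsf y(1+\mathsf y)^r+N^2\varepsilon\big).
\]
By local existence, persistence of regularity and Gronwall's lemma, $h$ exists on the whole interval, is smooth, and satisfies $\mathsf y\leq CN^2\varepsilon$.

The function $\tilde u=U+h$ solves $\E(\tilde u)=0$ on $\tilde J$. For $1\leq|\alpha|\leq s_{q+1}$,
\[
\norm{\partial^\alpha\tilde u}\leq CN^{2|\alpha|}\leq\tilde\Lambda^{|\alpha|/2}.
\]
On $\{|x|>\tilde a\}$ we have $\tilde u=h$, whose norm is at most $\tilde\Lambda^{-S_{q+1}}$. This is $(H_{q+1,\tilde\Lambda})$.

Finally,
\[
\tilde u-u=p+w+h+(u^\sharp-u)-(1-\chi)u^\sharp.
\]
For $|\alpha|\leq q$, the norm of $\partial^\alpha(\tilde u-u)$ is at most $CN^{2q+2}\vartheta b\leq b^{1/2}$. By Lemma \ref{lem:well} and $\xi_1\neq\xi_2$, we have $\norm{p(0)}_{L^2}\geq bN^{-1/2}$, while the other four terms are $O(b^{5/2})$ in $L^2$. This gives the lower bound and proves Proposition \ref{prop:step}.\qed

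\end{document}
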